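\documentclass[12pt, a4paper]{article}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage{a4wide}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{\textbf{Cyclic functions and singly generated invariant subspaces in Bergman spaces and growth classes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Beurling's theorem, a function $g \in H^p$ lies in the invariant subspace generated by $f$ exactly when $g/f$ is dominated by an outer function. We prove a counterpart of this statement for Bergman spaces and growth classes, with no restriction on $f$. The domination is now required only on the stars over closed subsets of the circle which have finite entropy with respect to $f$, a property expressed by a series in the values of $|f|$. In particular, we characterize the cyclic functions in these spaces. For the standard weights, $f$ is cyclic if and only if it is cyclic in Korenblum's algebra $A^{-\infty}$ and every set of finite $f$-entropy is a Beurling--Carleson set.
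\end{abstract}

\section{Background and results}

Consider a space $X$ of analytic functions in the unit disk $\D$ which is preserved by multiplication by $z$. For $f \in X$, let $[f]$ be the closure in $X$ of the polynomial multiples of $f$. We call $f$ \textit{cyclic} if $1 \in [f]$. When the polynomials are dense, this means that $[f] = X$.

In the Hardy classes $H^p$, Beurling's theorem identifies $[f]$ as the set of $g \in H^p$ for which $|g/f| \leq |O|$ in $\D$ for some \textit{outer function} $O$. Here outer means that
$$\log|O(z)| = P[\Lambda](z) := \int_\T P_z \Lambda \, dm, \qquad P_z(\zeta) = \frac{1-|z|^2}{|\zeta - z|^2},$$
where $m$ is the normalized Lebesgue measure of the circle $\T$ and $\Lambda \in L^1(m)$. Finding a comparable description in the Bergman spaces, even of the cyclic functions alone, is a long-standing problem. See \cite[Chapter 7]{HKZ} and \cite{AHR} for its history.

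Korenblum \cite{K81} and Roberts \cite{Rob} settled the case of a singular inner function: it is cyclic in a Bergman space if and only if its measure vanishes on the \textit{Beurling--Carleson sets}, the closed sets $E \subset \T$ with $\log \dist(\cdot, E) \in L^1(m)$. The subspaces generated by inner functions are described in \cite{HKZ96}. Malman \cite{Mal} deduced from a theorem of Ransford that cyclic singular inner functions exist in every growth class. For functions in the Nevanlinna class, entropy criteria covering wide families of radial weights were then obtained by Limani \cite{Lim} and by Bergqvist, Limani and Malman \cite{BLM}.

Much less is known outside the Nevanlinna class. In the algebra $A^{-\infty}$ of analytic functions which are $O((1-|z|)^{-N})$ for some $N$, Korenblum \cite{K77} showed that the cyclic functions are the zero-free ones whose $\kappa$-singular measure vanishes (see \cite{Han} for related algebras). His condition suffices in a Bergman space if $f$ has some integrability to spare \cite{BK}. However, Borichev and Hedenmalm \cite{BH} constructed non-cyclic functions $f$ for which even $1/f$ belongs to the space. Their functions fail to be cyclic because they are too \textit{large} on a massive set. Two general results of a different nature are also available. Aleman, Richter and Sundberg \cite{ARS} proved that cyclicity in the unweighted Bergman spaces is equivalent to Korenblum's notion of outerness, which involves the norms of all polynomial multiples of $f$. Recently Ivrii \cite{Ivr} parametrized the subspaces $[f]$ of the particular space $A^2_1$ through solutions of the Gauss curvature equation.

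Our aim is to describe $[f]$, for every $f$, by a condition of Korenblum--Roberts type. Let $d$ be the hyperbolic distance, given by the metric $2|dz|/(1-|z|^2)$. A positive function on $\D$ is \textit{regular} if its logarithm is Lipschitz with respect to $d$. For $0<p<\infty$, let $\LL^p$ consist of the continuous functions $F$ on $\D$ with
$$\|F\|^p := \int_\D |F(z)|^p \frac{dA(z)}{1-|z|} < \infty,$$
where $dA$ is the area measure. Let $\LL^\infty$ consist of the continuous functions which tend to zero at $\T$, with the supremum norm. For $0 < p \leq \infty$ and a regular weight $w \in \LL^p$ we set
$$A^p(w) = \{ f \text{ analytic in } \D : fw \in \LL^p\},$$
with the (quasi-)norm $\|fw\|$. The \textit{standard weights} $w = (1-|z|)^\gamma$, $\gamma > 0$, give all the classical weighted Bergman spaces and the growth classes $A^{-\gamma}_0$. The unweighted Bergman space corresponds to $\gamma = 1/p$. Logarithmic and non-radial weights are also allowed.

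Arc lengths $|I|$ and distances on $\T$ are measured by $m$, and dyadic arcs are open. Given a dyadic arc $I$ and a non-zero $f \in A^p(w)$, put
$$T_I = \{ r\zeta : \zeta \in \overline{I}, \ |I|/2 \leq 1-r \leq |I| \}, \qquad W_I = \max_{T_I} |f|w.$$
We say that a non-empty closed set $E \subset \T$ has \textit{finite $f$-entropy} if there are numbers $k_I \geq 0$, equal to zero whenever $I$ meets $E$, such that
\begin{equation} \label{unity}
\sum_I k_I 1_I = 1 \quad \text{almost everywhere on } \T
\end{equation}
and
\begin{equation} \label{entropy}
\sum_I k_I |I| \log^+ \frac{k_I^{1/p}}{W_I} < \infty.
\end{equation}
For $p = \infty$ we read $k_I^{1/p}$ as $1$. Such a set has measure zero. If all $k_I$ equal $0$ or $1$, then we are partitioning $\T \setminus E$, up to a null set, into dyadic arcs with $\sum |I| \log^+(1/W_I) < \infty$. A general family $\{k_I\}$ is an average of partitions. For $f = 1$ and a standard weight, one obtains precisely the Beurling--Carleson sets.

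Finally, we define the neighbourhoods of $E$ and the \textit{star} over $E$ by
$$E(r) = \{ \zeta \in \T : \dist(\zeta, E) \leq 1-r\}, \qquad \Gamma(E) = \{ r\zeta : 0 \leq r < 1, \ \zeta \in E(r)\}.$$
The following is our main result.

\begin{thm} \label{main}
Let $0 < p \leq \infty$, let $w \in \LL^p$ be regular, and let $f, g \in A^p(w)$ with $f \neq 0$. Set $R = g/f$. The following are equivalent.
\begin{enumerate}[(i)]
\item $g \in [f]$.
\item $R$ is analytic in $\D$, and for every set $E$ of finite $f$-entropy there is an outer function $O$ such that $|R| \leq |O|$ on $\Gamma(E)$.
\item $R$ is analytic in $\D$, and for every set $E$ of finite $f$-entropy we have
\begin{equation} \label{nomass}
\lim_{r \to 1^-} \int_{E(r)} \log^+ |R(r\zeta)| \, dm(\zeta) = 0.
\end{equation}
\end{enumerate}
In particular, $f$ is cyclic if and only if it has no zeros and \eqref{nomass} holds with $R = 1/f$ for every set of finite $f$-entropy.
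\end{thm}

If $1/R$ is a singular inner function, then \eqref{nomass} says that its measure puts no mass on $E$. Thus the Korenblum--Roberts criterion extends to all functions, once the entropy is computed with respect to the function itself. In the unweighted Bergman space with $p = 2$, every invariant subspace of index one is singly generated \cite{ARS}, so the theorem describes all such subspaces.

For the standard weights the criterion splits into two parts. We say that $f$ is cyclic in $A^{-\infty}$ if it is cyclic in $A_0^{-N}$ for some $N$. By \cite{BK}, this is the property characterized by Korenblum.

\begin{thm} \label{standard}
Let $0 < p \leq \infty$ and $w = (1-|z|)^\gamma$ with $\gamma > 0$. A non-zero function $f \in A^p(w)$ is cyclic if and only if
\begin{enumerate}[(i)]
\item $f$ is cyclic in $A^{-\infty}$, and
\item every set of finite $f$-entropy is a Beurling--Carleson set.
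\end{enumerate}
\end{thm}

Condition $(i)$ prevents $f$ from being too small. Condition $(ii)$ prevents it from being too large, and gives the exact extent of the phenomenon found in \cite{BH}. In the growth class $A_0^{-\gamma}$, condition $(ii)$ says that
\begin{equation} \label{growthform}
\sum_{I \in \tau} |I| \log^+ \frac{1}{|I|^\gamma \max_{T_I} |f|} < \infty \quad \Longrightarrow \quad \sum_{I \in \tau} |I| \log \frac{1}{|I|} < \infty
\end{equation}
for every family $\tau$ of disjoint dyadic arcs which covers almost all of $\T$.

We also record two consequences of Theorem \ref{main} in which entropy does not appear. The second one says that cyclicity is a local property.

\begin{cor} \label{local}
Let $p$, $w$ and $f$ be as in Theorem \ref{main}.
\begin{enumerate}[(a)]
\item If $g_1, \ldots, g_n \in [f]$, and $g \in A^p(w)$ satisfies $|g/f| \leq C(1 + \sum_j |g_j/f|)^C$ for some $C > 0$, then $g \in [f]$.
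\item Assume that $f$ has no zeros, and that each $\zeta \in \T$ has a neighbourhood in which $|f|$ is comparable to the modulus of some cyclic function $f_\zeta \in A^p(w)$. Then $f$ is cyclic.
\end{enumerate}
\end{cor}

Sections \ref{necsec} and \ref{sufsec} contain the proofs of Theorem \ref{main} and Corollary \ref{local}. As in Korenblum's work \cite{K77}, which uses linear programming, the approximating functions come from convex duality. The main point is that the level curves of a function built from the dual measure are Lipschitz graphs, and that they produce sets of finite $f$-entropy. Theorem \ref{standard} is proved in Section \ref{stdsec}, and Section \ref{endsec} contains some remarks and questions.

\section{Proof of necessity in Theorem \ref{main}} \label{necsec}

We fix $p$, $w$ and $f$. Let $z_I = (1-|I|)\zeta_I$, where $\zeta_I$ is the midpoint of $I$. The sets $T_I$ cover $\D$, their hyperbolic diameters are bounded by an absolute constant $D_0$, and $\int_{T_I} dA/(1-|z|) \asymp |I|$. We write $b_a$ for the Blaschke factor with zero at $a$, normalized by $b_a(0) = |a|$ and $b_0(z) = z$. We will use the inequality
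\begin{equation} \label{hyp}
d(z,z') \leq \log \frac{4|1-\overline{z}z'|^2}{(1-|z|^2)(1-|z'|^2)}.
\end{equation}

Call a family of numbers $c_I \geq 0$ \textit{admissible} if $\sum c_I^p |I| < \infty$ or, when $p = \infty$, if $c_I \to 0$ as $|I| \to 0$. Our first lemma uses a maximal function of Peetre type.

\begin{lemma} \label{envlemma}
If $\{c_I\}$ is admissible, then there is a regular $G \in \LL^p$ with $G \geq c_I$ on $T_I$ for all $I$. Every convergent sequence in $A^p(w)$ has a subsequence $\{g_n\}$ such that $\sup_n |g_n|w \leq G$ for a regular $G \in \LL^p$.
\end{lemma}

\begin{proof}
We may assume that some $c_I$ is positive. Set $K = 1 + 3/p$ and
$$G(z) = \sup_I c_I e^{K(D_0 - d(z,z_I))}.$$
For $p = \infty$ it is clear that $G$ is bounded and tends to zero at $\T$. Let $p < \infty$. We have $1-|z| \leq |I|e^{d(z,z_I)}$, and a hyperbolic disk of radius $s$ has hyperbolic area $O(e^s)$. Since $pK > 2$, it follows that
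$$\int_\D e^{-pKd(z,z_I)} \frac{dA(z)}{1-|z|} \leq C|I|.$$
Thus $\|G\|^p \leq C \sum c_I^p|I|$. In both cases $\log G$ is a supremum of $K$-Lipschitz functions which is finite somewhere, so $G$ is regular.

For $g \in A^p(w)$, put $c_I(g) = \max_{T_I} |g|w$. This family is admissible. For $p<\infty$, subharmonicity of $|g|^p$ and regularity of $w$ give more precisely $\sum c_I(g)^p|I| \leq C\|gw\|^p$. If $\|(g_n - g)w\| \leq 2^{-n}$, then $c_I(g) + \sup_n c_I(g_n - g)$ is admissible, and the second claim follows.
\end{proof}

An \textit{envelope} is a regular function $G \in \LL^p$ with $G \geq |f|w$. Envelopes exist by the lemma, and every regular function in $\LL^p$ is dominated by one. Let $u^\circ(z)$ denote the mean of $u$ over the hyperbolic disk $D(z,1)$ with respect to hyperbolic area. To an envelope $G$ we associate
$$\psi_0 = 1 + \log \frac{G}{|f|w}, \qquad \psi = \psi_0^\circ.$$
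The function $\psi$ is continuous and $\psi \geq 1$. Constants below may depend on $G$.

\begin{lemma} \label{psilemma}
For every envelope $G$ the following hold.
\begin{enumerate}[(a)]
\item If $d(z,z') \leq \rho$, then $\psi(z') \leq C_\rho \psi_0(z)$ and $\psi(z') \leq C_\rho \psi(z)$.
\item If $u$ is subharmonic and $u \leq \psi_0$, then $u \leq \psi$. In particular, $\log^+|R| \leq \psi$ whenever $R$ is analytic and $|Rf|w \leq G$.
\item If $|z| \leq r < 1$, then
$$\int_\T \psi(r\zeta) P_z(\zeta) \, dm(\zeta) \leq C\Big( \psi(z) + \log \frac{1-|z|}{1-r} \Big).$$
\item If $J$ is a dyadic arc and $t_J(\zeta) = \dist(\zeta, \T \setminus J)^2/|J|$, then
$$\int_J \psi\big((1-t_J(\zeta))\zeta\big) \, dm(\zeta) \leq C|J|\psi(z_J).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be the Lipschitz constant of $\log(G/w)$. Since $-\log|f|$ is superharmonic, the mean of $\psi_0$ over $D(z,\rho+1)$ is at most $\psi_0(z) + K(\rho+1)$. As $\psi_0 \geq 1$, this gives the first inequality in $(a)$, and averaging in $z$ gives the second. Part $(b)$ follows from $u \leq u^\circ$.

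By Jensen's formula, the mean of $\log|f|$ over the hyperbolic circle $\{|b_z| = s\}$ equals $\log|f(z)| + \sum_{f(a) = 0} \log^+(s/|b_a(z)|)$. This is a subharmonic function of $z$, since locally it is obtained from $\log|f|$ by replacing finitely many terms $\log|b_a|$ with $\log\max(|b_a|,s)$. Hence $(\log|f|)^\circ$ is subharmonic. Consequently, if $\omega$ is the harmonic measure at $z$ of a disk compactly contained in $\D$, then
\begin{equation} \label{supermean}
\int \psi \, d\omega \leq \psi(z) + 2K + K\int d(z, \cdot) \, d\omega.
\end{equation}

For $(c)$, note that the image of $P_z\,dm$ under $\zeta \mapsto r\zeta$ is the harmonic measure of $r\D$ at $rz$, and that $d(z,rz) \leq \log 4$. Moreover, $|1-\overline{z}r\zeta| \leq 2|1-\overline{z}\zeta|$ and $\int \log|1-\overline{z}\zeta| P_z(\zeta) \, dm(\zeta) = \log(1-|z|^2)$. So \eqref{hyp} gives
$$\int_\T d(z,r\zeta)P_z(\zeta) \, dm(\zeta) \leq \log\frac{16(1-|z|^2)}{1-r^2},$$
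and $(c)$ follows from \eqref{supermean} and $(a)$.

For $(d)$, let $a$ be an endpoint of $J$ and $h = |J|/2$. Consider the horocycle $\xi(\theta) = a(1-h+he^{i\theta})$, $|\theta| \leq \pi$. Its centre $z_0 = (1-h)a$ is at bounded hyperbolic distance from $z_J$. We have $1-|\xi(\theta)| \asymp h\theta^2$, and by \eqref{hyp} the distance from $z_0$ to any point of the segment $[z_0, \xi(\theta)]$ is at most $C + 2\log(\pi/|\theta|)$. Applying \eqref{supermean} to smaller concentric disks and using Fatou's lemma, we get
$$\int_{-\pi}^\pi \psi(\xi(\theta)) \, d\theta \leq C\psi(z_J).$$
For $|\theta| \leq 1$ the derivative of $\arg \xi(\theta)$ is comparable to $h$. Thus $\zeta = \xi/|\xi|$ sweeps out all points within distance $c|J|$ of $a$, with $dm \asymp |J|\,d\theta$ and $1-|\xi| \asymp \dist(\zeta,a)^2/|J|$. By $(a)$, this proves the required estimate for the parts of $J$ near its endpoints. On the rest of $J$, the point $(1-t_J(\zeta))\zeta$ is at bounded distance from $z_J$, and $(a)$ applies directly.
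\end{proof}

Envelopes allow us to make condition \eqref{entropy} linear in $k_I$.

\begin{lemma} \label{entlemma}
Let the numbers $k_I \geq 0$ satisfy \eqref{unity}. Then \eqref{entropy} holds if and only if $\sum_I k_I|I|\psi(z_I) < \infty$ for every envelope.
\end{lemma}

\begin{proof}
Note that $\sum k_I|I| = 1$. The family $G_I = \max_{T_I} G$ is admissible, and
$$\psi(z_I) \asymp \min_{T_I} \psi_0 \asymp 1 + \log(G_I/W_I).$$
Here we used Lemma \ref{psilemma}$(a)$ and the fact that $T_I \cap D(z_I,1)$ has hyperbolic area bounded from below.

Let $p < \infty$. If \eqref{entropy} holds, we use the inequality
$$k_I \log(G_I/W_I) \leq k_I \log^+(k_I^{1/p}/W_I) + G_I^p/p.$$
For the converse, we choose an envelope with $G_I \geq k_I^{1/p}$ by Lemma \ref{envlemma}.

Let $p = \infty$. One implication follows from the boundedness of $G$. For the other, choose $c_I \in (0,1)$ tending to zero so slowly that $\sum k_I|I|\log(1/c_I) < \infty$, and take an envelope with $G_I \geq c_I$.
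\end{proof}

Given $\{k_I\}$ satisfying \eqref{unity} and $s \in (0,1)$, let $\tau_s$ be the family of maximal dyadic arcs $J$ such that $\sum_{I \supseteq J} k_I > s$. These arcs are disjoint, cover almost all of $\T$, and have $k_J > 0$. If $s' > s$, then each arc of $\tau_{s'}$ lies in an arc of $\tau_s$. The set $\{s : J \in \tau_s\}$ is an interval of length $k_J$, so
\begin{equation} \label{layer}
\sum_I k_I x_I = \int_0^1 \sum_{J \in \tau_s} x_J \, ds \qquad \text{whenever } x_I \geq 0.
\end{equation}

By a \textit{profile} we mean a Lipschitz function $t: \T \to [0,1)$ which is positive almost everywhere. We set
$$\Omega_t = \{ r\zeta : \zeta \in \T, \ 0 \leq r < 1 - t(\zeta)\}, \qquad \Lambda_t(\zeta) = \psi\big((1-t(\zeta))\zeta\big).$$

\begin{lemma} \label{proflemma}
If $E$ has finite $f$-entropy and $G$ is an envelope, then there is a $1$-Lipschitz profile $t \leq \frac12 \dist(\cdot, E)$ with $\Lambda_t \in L^1(m)$.
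\end{lemma}

\begin{proof}
By Lemma \ref{entlemma} and \eqref{layer}, there is an $s$ with $\sum_{J \in \tau_s} |J|\psi(z_J) < \infty$. The arcs of $\tau_s$ do not meet $E$. Take $t = \sup_{J \in \tau_s} t_J$ and apply Lemma \ref{psilemma}$(d)$.
\end{proof}

The last ingredient is a Phragm\'en--Lindel\"of principle.

\begin{lemma} \label{maxlemma}
Let $t$ be a profile with $\Lambda_t \in L^1(m)$. Let $u$ be continuous and subharmonic in $\D$, with $0 \leq u \leq \psi$ and
\begin{equation} \label{flat}
\lim_{r \to 1^-} \int_{\{t \leq 1-r\}} u(r\zeta) \, dm(\zeta) = 0.
\end{equation}
Then $u \leq CP[\Lambda_t]$ on $\overline{\Omega_t} \cap \D$, where $C$ depends only on $G$, $w$ and the Lipschitz constant of $t$. Condition \eqref{flat} is automatic if $u$ is bounded.
\end{lemma}

\begin{proof}
Let $z = (1-t(\zeta))\zeta \in \partial\Omega_t \cap \D$. On an arc of length $c\,t(\zeta)$ centred at $\zeta$ we have $t \asymp t(\zeta)$, and therefore $\Lambda_t \asymp \psi(z)$ by Lemma \ref{psilemma}$(a)$. Hence $u(z) \leq \psi(z) \leq CP[\Lambda_t](z)$. Let $u_r(\zeta) = u(r\zeta) 1_{\{t \leq 1-r\}}(\zeta)$. A boundary point of $\Omega_t \cap r\D$ either lies in $\partial\Omega_t \cap \D$ or has the form $r\zeta$ with $t(\zeta) < 1-r$. So the maximum principle gives
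$$u(z) \leq CP[\Lambda_t](z) + P[u_r](z/r), \qquad z \in \Omega_t \cap r\D.$$
By \eqref{flat}, the last term tends to zero as $r \to 1$. The final assertion holds because $t > 0$ almost everywhere.
\end{proof}

Since $P[\Lambda](r\,\cdot) \to \Lambda$ in $L^1(m)$ for $\Lambda \in L^1(m)$, we also have
\begin{equation} \label{ui}
\lim_{r \to 1^-} \int_{B_r} P[\Lambda](r\zeta) \, dm(\zeta) = 0 \qquad \text{whenever } m(B_r) \to 0.
\end{equation}

\begin{proof}[Proof of $(i) \Rightarrow (ii) \Rightarrow (iii)$ in Theorem \ref{main}]
Let $p_nf \to g$, where the $p_n$ are polynomials. Then $R$ is analytic and $p_n \to R$ locally uniformly. By Lemma \ref{envlemma} we may assume that $|p_nf|w \leq G$ for all $n$ and one envelope $G$. Given $E$ of finite $f$-entropy, let $t$ be as in Lemma \ref{proflemma}. Lemmas \ref{psilemma}$(b)$ and \ref{maxlemma} give $\log^+|p_n| \leq CP[\Lambda_t]$ on $\Omega_t$, with $C$ independent of $n$. The same bound then holds for $\log^+|R|$. Since $\Gamma(E) \subset \Omega_t$, this proves $(ii)$. Finally, $(ii)$ implies $(iii)$ by \eqref{ui}.
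\end{proof}

\section{Proof of sufficiency in Theorem \ref{main}} \label{sufsec}

The duality argument will provide a measure with the properties assumed in the next lemma. The lemma converts it into sets of finite $f$-entropy.

\begin{lemma} \label{levellemma}
Let $\nu$ be a probability measure on $\D$ such that $\int P_z(\zeta) \, d\nu(z)$ agrees for almost every $\zeta$ with a trigonometric polynomial $q(\zeta)$. Assume that $\int \psi \, d\nu < \infty$ for every envelope. Then there are a number $L > 0$, profiles $t_c$ with a common Lipschitz constant which increase with $c \in (0,L)$, and sets $F_c$ of finite $f$-entropy, such that
\begin{enumerate}[(a)]
\item $\int_{|z| \geq r} P_z(\zeta) \, d\nu(z) \leq \int_0^L 1_{\{t_c < 1-r\}}(\zeta) \, dc$ for almost every $\zeta$ and all $r \in (0,1)$,
\item $\int_0^L \int_\T \Lambda_{t_c} \, dm \, dc < \infty$ for every envelope,
\item $\dist(\cdot, F_c) \leq t_c$.
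\end{enumerate}
\end{lemma}

\begin{proof}
Put $L = 1 + \max q$. For $0 \leq r < 1$ and $\zeta \in \T$, define
$$\kappa(r,\zeta) = L - q(\zeta) + \int_{|z| < r} \frac{P_z(\zeta)}{1-|z|} \, d\nu(z), \qquad \beta(r,\zeta) = L - \int_0^r \kappa(s,\zeta) \, ds.$$
Then $\kappa \geq 1$, and $\beta$ is locally Lipschitz and strictly decreasing in $r$. By Fubini's theorem,
\begin{equation} \label{total}
\int_0^1 \kappa(r,\zeta) \, dr = L \qquad \text{for almost every } \zeta.
\end{equation}
Let $\partial$ denote differentiation along $\T$. Since $|\partial P_z| \leq CP_z/(1-|z|)$, we have
$$|\partial \beta(r,\zeta)| \leq |\partial q(\zeta)| + \int_{|z|<r} \frac{r-|z|}{1-|z|} |\partial P_z(\zeta)| \, d\nu(z) \leq A\kappa(r,\zeta)$$
for a constant $A$. The derivative of $\beta$ with respect to $r$ is $-\kappa$ almost everywhere. It follows that
\begin{equation} \label{cone}
\beta\big(r + A\dist(\zeta,\zeta'), \zeta'\big) \leq \beta(r,\zeta) \qquad \text{if } r + A\dist(\zeta,\zeta') < 1.
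\end{equation}
For $0 < c < L$ we define
$$t_c(\zeta) = 1 - \sup\{ r \in [0,1) : \beta(r,\zeta) > c\}.$$
This function is $A$-Lipschitz by \eqref{cone}, smaller than $1$ since $\beta(0,\zeta) = L$, and positive wherever \eqref{total} holds. So it is a profile, and it increases with $c$. Moreover, $t_c(\zeta) < 1-r$ if and only if $\beta(r,\zeta) > c$. At a point where \eqref{total} holds, the right-hand side in $(a)$ thus equals $\beta(r,\zeta) = \int_r^1 \kappa(s,\zeta)\,ds$, and $(a)$ follows.

At such a point, the substitution $c = \beta(r,\zeta)$ gives
$$\int_0^L \Lambda_{t_c}(\zeta) \, dc = \int_0^1 \psi(r\zeta)\kappa(r,\zeta) \, dr.$$
By Lemma \ref{psilemma}$(c)$,
$$\frac{1}{1-|z|} \int_{|z|}^1 \int_\T \psi(r\zeta)P_z(\zeta) \, dm(\zeta) \, dr \leq C\psi(z), \qquad z \in \D.$$
Hence the double integral in $(b)$ is at most $CL\psi(0) + C\int \psi \, d\nu$, which is finite.

Let $\mathcal{W}(t_c)$ be the family of maximal dyadic arcs $I$ with $|I| \leq \inf_I t_c$. These arcs cover almost all of $\T$, and by maximality
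\begin{equation} \label{whitney}
|I| \leq t_c \leq 2(A+1)|I| \qquad \text{on } I \in \mathcal{W}(t_c).
\end{equation}
Let $F_c$ be the complement of their union. Then $(c)$ holds. For $s < c$, each arc of $\mathcal{W}(t_s)$ lies in an arc of $\mathcal{W}(t_c)$, and so does not meet $F_c$. Let $k_I$ be $1/c$ times the length of the interval $\{ s \in (0,c) : I \in \mathcal{W}(t_s)\}$. These numbers satisfy \eqref{unity}. By \eqref{whitney}, Lemma \ref{psilemma}$(a)$ and part $(b)$,
$$\sum_I k_I|I|\psi(z_I) \leq \frac{C}{c} \int_0^c \int_\T \Lambda_{t_s} \, dm \, ds < \infty$$
for every envelope. By Lemma \ref{entlemma}, $F_c$ has finite $f$-entropy.
\end{proof}

We can now treat quotients without zeros.

\begin{prop} \label{zerofree}
Let $R$ be analytic and zero-free in $\D$. Assume that $R$ is the pointwise limit of functions $R_j$ which satisfy condition $(iii)$ of Theorem \ref{main}, and that $|R_jf|w \leq G$ for all $j$ and one envelope $G$. Then $Rf \in [f]$.
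\end{prop}

\begin{proof}
Write $g = Rf$ and $U = \log|R|$. Fix a branch of $\log R$ and an integer $N \geq 1$. Let $\mathcal{H}$ be the affine space of real parts of analytic polynomials $Q$ with $Q - \log R = O(z^{N+1})$ at the origin. For real $\varphi \in C(\cD)$ put
$$\Phi(\varphi) = \log \|e^\varphi fw\|.$$
This functional is continuous and monotone, and it is convex by H\"older's inequality. It satisfies $\Phi(\varphi + c) = \Phi(\varphi) + c$ for constants $c$. We claim that
\begin{equation} \label{claim}
\mu := \inf_{h \in \mathcal{H}} \Phi(h) \leq \log\|gw\|.
\end{equation}

We may assume that $\mu > -\infty$. By the Hahn--Banach theorem, there is a non-zero real measure $\nu$ on $\cD$ with $\int \varphi \, d\nu \leq \int h \, d\nu$ whenever $\Phi(\varphi) < \mu$ and $h \in \mathcal{H}$. Monotonicity of $\Phi$ forces $\nu \geq 0$, and we normalize $\nu$ to have mass $1$. The function $h \mapsto \int h \, d\nu$ is bounded below on the affine space $\mathcal{H}$, so it is equal to a constant $\lambda$ there. Adding a suitable constant to $\varphi$, we obtain
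\begin{equation} \label{dual}
\int \varphi \, d\nu \leq \lambda - \mu + \Phi(\varphi), \qquad \varphi \in C(\cD).
\end{equation}
Taking $\varphi = s|z|^n$ and letting $n \to \infty$ gives $s\nu(\T) \leq \lambda - \mu + \Phi(0)$ for all $s > 0$. Thus $\nu(\T) = 0$.

A lower semicontinuous function on $\D$ which is bounded below is the increasing limit on $\D$ of functions in $C(\cD)$. We apply \eqref{dual} to such approximations of $\psi_0$, formed with an arbitrary envelope, and find that $\int \psi_0 \, d\nu < \infty$. By Lemma \ref{psilemma}$(a)$, $\int \psi \, d\nu < \infty$ for every envelope. In the same way,
$$\int \max(U,-n) \, d\nu \leq \lambda - \mu + \log\big\|\max(|g|, e^{-n}|f|)w\big\|,$$
and letting $n \to \infty$ we get
\begin{equation} \label{upper}
\int U \, d\nu \leq \lambda - \mu + \log\|gw\|.
\end{equation}
To prove \eqref{claim}, it remains to show that $\lambda \leq \int U \, d\nu$.

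Since $\int h \, d\nu$ is constant on $\mathcal{H}$, we have $\int z^n \, d\nu = 0$ for $n > N$. So the integrable function $\int P_z \, d\nu(z)$ agrees almost everywhere with a trigonometric polynomial $q$ of degree at most $N$, and Lemma \ref{levellemma} applies. The expansions of $U$ and of any $h \in \mathcal{H}$ agree up to order $N$, whence
$$\lambda = \int_\T hq \, dm = \lim_{r \to 1^-} \int_\T U(r\zeta)q(\zeta) \, dm(\zeta).$$
Splitting $\nu$ at the radius $r$ and using Lemma \ref{levellemma}$(a)$, we get
\begin{equation} \label{split}
\int_\T U(r\zeta)q(\zeta) \, dm(\zeta) \leq \int_{|z|<r} U(rz) \, d\nu(z) + \int_0^L \int_{\{t_c < 1-r\}} U^+(r\zeta) \, dm(\zeta) \, dc.
\end{equation}

From now on, $\psi$ is formed with the envelope $G$ from the statement. For $|z| < r$ we have $U(rz) \leq \psi(rz) \leq C\psi(z)$. By Fatou's lemma, the upper limit of the first term on the right in \eqref{split} is at most $\int U \, d\nu$.

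As for the second term, Lemma \ref{levellemma}$(c)$ gives $\{t_c \leq 1-r\} \subset F_c(r)$. Our assumption on $R_j$ therefore shows that $u = \log^+|R_j|$ satisfies \eqref{flat} with $t = t_c$. Applying Lemma \ref{maxlemma} and letting $j \to \infty$, we obtain
$$U^+ \leq CP[\Lambda_{t_c}] \quad \text{on } \Omega_{t_c}$$
for almost every $c$, with $C$ independent of $c$. The inner integral in the second term of \eqref{split} is thus at most $C\int \Lambda_{t_c} \, dm$, and it tends to zero by \eqref{ui}. By Lemma \ref{levellemma}$(b)$ and dominated convergence, the second term tends to zero. Hence $\lambda \leq \int U \, d\nu$, and \eqref{upper} gives \eqref{claim}.

By \eqref{claim}, there are polynomials $Q_N$ such that the functions $g_N = e^{Q_N}f \in [f]$ satisfy
$$g_N - g = O(z^{N+1}), \qquad \limsup_{N \to \infty} \|g_Nw\| \leq \|gw\|.$$
The sequence $\{g_N\}$ is locally bounded, so $g_N \to g$ pointwise by the Schwarz lemma. If $p < \infty$, then Fatou's lemma applied to $2^p(|g_N|^p + |g|^p) - |g_N - g|^p \geq 0$ shows that $g_N \to g$ in $A^p(w)$. If $p = \infty$, then $g_Nw \to gw$ boundedly and pointwise, hence weakly in $\LL^\infty = C_0(\D)$. In both cases $g \in [f]$.
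\end{proof}

To remove the zeros of $R$ we use the products of Horowitz \cite{Hor}, estimated by Jensen's formula as in Luecking's work \cite{Lue}.

\begin{proof}[Proof of $(iii) \Rightarrow (i)$ in Theorem \ref{main}]
We may assume that $g \neq 0$. Choose an envelope $G \geq |g|w$, and let $K$ be the Lipschitz constant of $\log(G/w)$. Let $a_1, a_2, \ldots$ be the zeros of $R$, repeated according to multiplicity. The list may be finite or empty. Fix $z$ with $g(z) \neq 0$ and put $\rho_i = |b_{a_i}(z)|$. Jensen's formula on the circle $\{|b_z| = s\}$ gives
$$\log|g(z)| + \sum_i \log^+\frac{s}{\rho_i} \leq \log\frac{G(z)}{w(z)} + K\log\frac{1+s}{1-s}.$$
We integrate this against $2s\,ds$ over $(0,1)$. Since $\log(1+x) \geq x - x^2/2$ for $x = 1-\rho \geq 0$, we have
$$\int_0^1 2s\log^+\frac{s}{\rho} \, ds = \log\frac1\rho - \frac{1-\rho^2}{2} \geq \log\frac{1}{\rho(2-\rho)} \geq (1-\rho)^2.$$
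Put $B_i = b_{a_i}(2-b_{a_i}) = 1 - (1-b_{a_i})^2$, so that $|B_i(z)| \geq \rho_i(2-\rho_i)$. We conclude that $\sum (1-|a_i|)^2 < \infty$, that $\prod B_i$ converges locally uniformly, and that
\begin{equation} \label{horowitz}
\Big| g \Big/ \prod_{i \in S} B_i \Big| \, w \leq e^{2K}G
\end{equation}
in $\D$ for every set of indices $S$.

Each function $R_j = R/(B_1 \cdots B_j)$ satisfies $(iii)$, because $|B_1 \cdots B_j|$ is bounded away from zero near $\T$. These functions converge to the zero-free function $R_* = R/\prod B_i$. By \eqref{horowitz} and Proposition \ref{zerofree}, $R_*f \in [f]$. Each $B_i$ is analytic in a neighbourhood of $\cD$, so
$$g \Big/ \prod_{i > j} B_i = B_1 \cdots B_j R_* f \in [f].$$
As $j \to \infty$, these functions converge to $g$ locally uniformly, and by \eqref{horowitz} also in $A^p(w)$. Thus $g \in [f]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
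Part $(a)$ is immediate from condition $(iii)$. For $(b)$, let $E$ have finite $f$-entropy, with coefficients $k_I$. Choose $n$ so large that the closed Carleson box over each dyadic arc $J$ of length $2^{-n}$ lies in the interior of one of the given neighbourhoods, say that of $\zeta$. We claim that $E \cap \overline{J}$, if non-empty, has finite $f_\zeta$-entropy. If $E \cap J = \emptyset$, use the partition into arcs of length $2^{-n}$. Otherwise $k_I = 0$ for $I \supseteq J$. We then keep the coefficients $k_I$ with $I \subset J$, assign the coefficient $1$ to the other arcs of length $2^{-n}$, and $0$ to all remaining arcs. This proves the claim.

By Theorem \ref{main}, \eqref{nomass} holds for the set $E \cap \overline{J}$ with $R = 1/f_\zeta$, and hence with $R = 1/f$. Summing over $J$ gives \eqref{nomass} for $E$, so $f$ is cyclic.
\end{proof}

\section{The case of standard weights} \label{stdsec}

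Harmonic measure in $\Omega_t$ need not be comparable to arc length. The next lemma gets around this by passing to a larger domain. The damping used in its proof is in the spirit of a construction of Jones \cite{Jon}.

\begin{lemma} \label{greenlemma}
Let $t \leq 1/2$ be a $1$-Lipschitz profile with $\Lambda_t \in L^1(m)$. There is a profile $\tilde{t} \leq t$ with $\Lambda_{\tilde{t}} \in L^1(m)$ such that the Green function $\mathcal{G}$ of $\Omega_{\tilde{t}}$ with pole at the origin satisfies
$$\mathcal{G}(z) \geq (1-|z|)/2, \qquad z \in \Omega_t.$$
\end{lemma}

\begin{proof}
On the set $\{t > 0\}$, consider the Marcinkiewicz integral
$$M(\zeta) = 1 + \int_\T \frac{t(\xi) \, dm(\xi)}{(\dist(\zeta,\xi) + t(\zeta))^2}.$$
Since $\dist(\zeta,\xi) + t(\xi) \leq 2(\dist(\zeta,\xi) + t(\zeta))$, Fubini's theorem shows that $M \in L^1(m)$. Also, $M$ is locally Lipschitz with $|\partial M| \leq 4M/t$. Put $\tilde{t} = \varepsilon t/M^2$ on $\{t>0\}$ and $\tilde t = 0$ elsewhere, where $0 < \varepsilon \leq 1/9$ will be chosen below. This is a $9\varepsilon$-Lipschitz profile.

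Let $\mathcal{W}(t)$ be defined as in the proof of Lemma \ref{levellemma}. On an arc $I \in \mathcal{W}(t)$ we have $t \asymp |I|$ and $M \asymp M(\zeta_I)$. We apply parts $(a)$ and $(c)$ of Lemma \ref{psilemma}, the latter with $z = z_I$ and $1-r = \varepsilon|I|/M(\zeta_I)^2$, and obtain
$$\int_I \Lambda_{\tilde{t}} \, dm \leq C\int_I \big(\Lambda_t + \log(M^2/\varepsilon)\big) \, dm.$$
Thus $\Lambda_{\tilde{t}} \in L^1(m)$.

Fix $z = (1-y)\zeta_0 \in \Omega_t$, so that $y > t(\zeta_0)$. Write $\delta = \dist(\cdot,\zeta_0)$ and
$$V(s) = \int_{\{\delta \geq s\}} \frac{t \, dm}{(\delta + y)^2}.$$
If $\delta(\xi) \geq \delta(\zeta)$, then $\dist(\zeta,\xi) + t(\zeta) \leq 3(\delta(\xi) + y)$. Hence $M(\zeta) \geq 1 + V(\delta(\zeta))/9$, and
$$P[\tilde{t}](z) \leq C_1\varepsilon y \int_\T \frac{t \, dm}{(\delta+y)^2M^2} \leq C_1\varepsilon y\int_0^{1/2} \frac{-V'(s) \, ds}{(1+V(s)/9)^2} \leq 9C_1\varepsilon y$$
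with an absolute constant $C_1$.

The function $\log(1/|z|) - \mathcal{G}(z)$ is harmonic in $\Omega_{\tilde{t}}$, with boundary values $\log(1/|z|)$. These vanish on $\T$. At a boundary point $z = (1-\tilde{t}(\zeta))\zeta \in \D$ they are at most $2\tilde{t}(\zeta) \leq C_2P[\tilde{t}](z)$, where $C_2$ is absolute because $\tilde{t}$ is $1$-Lipschitz. By the maximum principle,
$$\mathcal{G}(z) \geq \log(1/|z|) - C_2P[\tilde{t}](z) \geq (1 - 9C_1C_2\varepsilon)(1-|z|), \qquad z \in \Omega_t.$$
It remains to take $\varepsilon$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{standard}]
Assume that $p_nf \to 1$ in $A^p(w)$ for some polynomials $p_n$. Condition $(i)$ holds because $A^p(w)$ embeds continuously in $A_0^{-N}$ for large $N$. Let $E$ have finite $f$-entropy. Passing to a subsequence, choose an envelope $G$ which dominates $(1-|z|)^{\gamma/2}$ and all the functions $|p_nf|w$. Take $t$ from Lemma \ref{proflemma} and then $\tilde{t}$ from Lemma \ref{greenlemma}.

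Lemma \ref{maxlemma} applied to $\log^+|p_n|$ gives $\log^+(1/|f|) \leq CP[\Lambda_{\tilde{t}}]$ on $\overline{\Omega_{\tilde{t}}} \cap \D$. By \eqref{ui}, the subharmonic functions
$$u_s(z) = \Big( \frac{\gamma}{2}\log\frac{1}{1-s|z|^2} - \log|f(z)| \Big)^+, \qquad 0 < s < 1,$$
therefore satisfy \eqref{flat} for the profile $\tilde{t}$. Our choice of $G$ ensures that $u_s \leq \psi_0$, so $u_s \leq \psi$. Applying Lemma \ref{maxlemma} again and letting $s \to 1$, we obtain
$$\frac{\gamma}{2}\log\frac{1}{1-|z|^2} \leq \log|f(z)| + CP[\Lambda_{\tilde{t}}](z), \qquad z \in \Omega_{\tilde{t}}.$$
The right-hand side is harmonic, and the left-hand side has Laplacian $2\gamma(1-|z|^2)^{-2}$. By the Riesz decomposition theorem, $\mathcal{G}(z)(1-|z|^2)^{-2}$ is integrable over $\Omega_{\tilde{t}}$. Lemma \ref{greenlemma} now gives $\int_{\Omega_t} dA/(1-|z|) < \infty$, that is, $\log t \in L^1(m)$. Since $t \leq \dist(\cdot,E)$, the set $E$ is a Beurling--Carleson set. This proves $(ii)$.

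Conversely, assume $(ii)$ and that $f$ is cyclic in $A_0^{-N}$. Then $f$ has no zeros. Let $E$ have finite $f$-entropy with respect to $A^p(w)$, with coefficients $k_I$ and associated partitions $\tau_s$. Choose an envelope $G \geq w$. Then $\log^+(1/\max_{T_J}|f|) \leq C\psi(z_J)$. By Lemma \ref{entlemma} and \eqref{layer}, there is an $s$ with
\begin{equation} \label{sum1}
\sum_{J \in \tau_s} |J| \log^+\frac{1}{\max_{T_J}|f|} < \infty.
\end{equation}
The closed set $F$ whose complementary arcs are the members of $\tau_s$ has finite $f$-entropy. Indeed, averaging the partitions $\tau_{s'}$ over $s' \in (s,1)$ gives coefficients $k_I' \leq k_I/(1-s)$ which satisfy \eqref{unity} and \eqref{entropy}, and which vanish on arcs meeting $F$. By $(ii)$, $F$ is a Beurling--Carleson set, which means that
\begin{equation} \label{sum2}
\sum_{J \in \tau_s} |J|\log\frac{1}{|J|} < \infty.
\end{equation}
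The arcs of $\tau_s$ do not meet $E$. So \eqref{sum1} and \eqref{sum2} show that $E$ has finite $f$-entropy with respect to $A_0^{-N} = A^\infty((1-|z|)^N)$ as well. Theorem \ref{main}, applied in that space, gives \eqref{nomass} for $E$ and $R = 1/f$. Since $E$ was arbitrary, Theorem \ref{main} applied in $A^p(w)$ shows that $f$ is cyclic there.
\end{proof}

For $p = \infty$, identity \eqref{layer} shows that coefficients $k_I \in \{0,1\}$ suffice in the definition of finite $f$-entropy. This gives the form \eqref{growthform} of condition $(ii)$.

\section{Some closing remarks and questions} \label{endsec}

None of the earlier cyclicity theorems was used in the proofs, and it is easy to see how the classical ones fit in. Let $w = (1-|z|)^\gamma$, and suppose that $f(1-|z|)^{\gamma - \varepsilon} \in \LL^p$ for some $\varepsilon \in (0,\gamma)$. Then there is an envelope with $\psi \geq \varepsilon\log(1/(1-|z|))$, and Lemma \ref{proflemma} shows that condition $(ii)$ of Theorem \ref{standard} holds automatically. This is the theorem of Brown and Korenblum \cite{BK}. For singular inner $f$, the same observation and Theorem \ref{main} give the sufficiency part of the Korenblum--Roberts theorem. The examples in \cite{BH} show that condition $(ii)$ cannot be omitted in general.

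Our argument leaves the following questions open.

\begin{enumerate}
\item Regular weights decay at most like a power of $1-|z|$. For which faster decaying weights does Theorem \ref{main} remain true?
\item The polynomials $Q_N$ in Proposition \ref{zerofree} nearly solve a convex minimization problem, but the proof gives no formula for them. Can they be constructed directly, with a rate of approximation?
\item The norm of $A^p(w)$ is monotone in the modulus of the function, and we used this throughout. Is there a substitute for $f$-entropy in the Bloch space, or in the spaces $\ell^p_a$, $p > 2$, considered in \cite{Mal}?
\end{enumerate}

\end{document}
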